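\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fl}[1]{\lfloor #1 \rfloor}
\newcommand{\ce}[1]{\lceil #1 \rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Modular Multiplication in a Single Register}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that multiplication by a unit modulo an $n$-bit integer has a reversible circuit of polynomial size on the $n$ input wires alone, subject only to a necessary parity condition that disappears for quantum circuits. With $O(\log n)$ ancillas, nearly linear size suffices. These results answer Zalka's question of whether one register is enough for modular multiplication. They imply that Shor's algorithm runs on $n+1$ qubits, down from about $1.5n$, and with a nearly quadratic number of gates on $n+O(\log n)$ qubits.
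\end{abstract}

\maketitle

\section*{Introduction}

A \emph{circuit} is a sequence of NOT, CNOT, and Toffoli gates, and its \emph{size} is the number of gates. A \emph{register} $v$ is a list of $|v|$ wires, read as a binary integer; additions to $v$ are modulo $2^{|v|}$. An \emph{ancilla} is an extra wire that begins and ends at zero. A \emph{borrowed} wire begins with an arbitrary value, which must be restored. A \emph{full gate} is a NOT controlled by all other wires. Intervals $[s,t)$ consist of integers, logarithms are binary, and $\Ot(f)$ means $f\cdot(\log f)^{O(1)}$. Let $n\ge4$ and $0<a<N\le 2^n$, with $\gcd(a,N)=1$, and define a permutation of $[0,2^n)$ by
$$\mu_{a,N}(x)=\begin{cases} ax \bmod N & \text{if } x<N,\\ x&\text{otherwise.}\end{cases}$$
For odd $N$, its sign is the Jacobi symbol $\big(\frac aN\big)$, by the lemma of Zolotarev and Frobenius \cite{BC}. Our main result is that this permutation can be computed efficiently with no workspace at all.

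\begin{theorem}\label{thm:zero}
If $\mu_{a,N}$ is even, then it is computed by a circuit of size $O(n^3\log n)$ on exactly $n$ wires. If $\mu_{a,N}$ is odd, then it is computed by such a circuit followed by one full gate, and no circuit on $n$ wires computes it.
\end{theorem}

A few ancillas reduce the size considerably.

\begin{theorem}\label{thm:few}
The map $x\mapsto ax\bmod N$ on $[0,N)$ is computed in place, on a register of $n$ wires,
\begin{enumerate}[(i)]
\item by a circuit of size $O(n^2\log n)$ with seven ancillas, and
\item by a circuit of size $\Ot(n)$ with $O(\log n)$ ancillas.
\end{enumerate}
\end{theorem}

All three circuits are exact, and can be generated from $a$ and $N$ in deterministic polynomial time.\footnote{The factor $\log n$ in Theorems \ref{thm:zero} and \ref{thm:few}(i) comes only from the constant adder of \cite{HRS}. Luo and Li have recently announced an adder of linear size \cite{LL}. We have not optimized the logarithmic factors in Theorem \ref{thm:few}(ii), which are large.} Our splitting of the register into two parts is loosely modeled on Urschel's factorization of $\mathrm{SL}_{2n}(\mathbb F)$ into six block unitriangular matrices \cite{Urschel}. There, a linear map is applied in place by letting the two halves of a vector update each other in turn, and what remains after block elimination is absorbed as a commutator. That theorem does not apply here, as $\Z/N\Z$ need not split into two halves. However, $\Z/N\Z$ is the quotient of $\Z^2$ by the lattice $\{(z,h)\mid z+ah\equiv0\bmod N\}$. We store a residue as a pair $(z,h)$ with $n+O(1)$ bits in total, and let the coordinates update each other while the boundary between them moves across the register. Conjugations and commutators then allow the register to serve as its own workspace.

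Theorem \ref{thm:zero} settles an open problem about the space needed for Shor's algorithm \cite{Shor}. The quantum part of that algorithm, order finding, consists of $2n$ multiplications by known units modulo $N$, controlled by a single qubit that is repeatedly measured and reset \cite{GN,PP}. Parker and Plenio described it as running on $n+1$ qubits \cite{PP}, but, as Zalka pointed out \cite[Sec.~2]{Zalka}, their count assumes an efficient multiplier without workspace, and none was known.\footnote{The case $N=2^n$ is special, as multiplication is then triangular in the bits. See \cite{HSW} for recent ancilla-free arithmetic modulo powers of two.} The standard multiplier uses a second register, which leads to totals of $2n+3$ \cite{Beauregard}, $2n+2$ \cite{HRS}, and $2n+1$ qubits \cite{Gidney}. Kahanamoku-Meyer and Yao obtained $O(n^{2+\epsilon})$ gates on $2n+O(\log n)$ qubits \cite{KMY}. In 2006, Zalka reached $\ce{1.5n}+2$ qubits by writing $a$ as a quotient of two numbers of half the length; to our knowledge, this has remained the smallest count for Shor's algorithm. He asked whether a modular multiplication could be done in one $n$-qubit register, and with $O(n)$ gates, and doubted that it could \cite[Sec.~4.5]{Zalka}. Theorem \ref{thm:zero} shows that one register suffices. Theorem \ref{thm:few}(ii) comes within logarithmic terms of both targets at once, though it leaves the bound $O(n)$ itself open.

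\begin{corollary}\label{cor:shor}
For every $N\le 2^n$, Shor's order-finding algorithm modulo $N$ can be run, with no change to its output distribution,
\begin{enumerate}[(i)]
\item on $n+1$ qubits with $O(n^4\log n)$ one- and two-qubit gates,
\item on $n+8$ qubits with $O(n^3\log n)$ such gates, and
\item on $n+O(\log n)$ qubits with $\Ot(n^2)$ such gates.
\end{enumerate}
\end{corollary}

To see this, attach the control qubit to every gate. A controlled Toffoli gate takes $O(1)$ one- and two-qubit gates, and a controlled full gate takes $O(n^2)$, in both cases without ancillas \cite[Sec.~7]{Barenco}. The same bounds hold for Shor's discrete logarithm algorithm modulo $N$. Other factoring algorithms offer different trade-offs. For RSA moduli, Chevignard, Fouque, and Schrottenloher avoid storing residues modulo $N$ altogether, and use $n/2+o(n)$ qubits and $O(n^3)$ gates per run \cite{CFS}. We do not improve that qubit count, which relies on the special form of $N$. Regev's algorithm uses fewer gates per run, but several times $n$ qubits \cite{Regev,VG}.

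\section*{Proof of Theorems \ref{thm:zero} and \ref{thm:few}}

We first express modular multiplication as a sequence of updates between two registers (Lemma \ref{lm:euclid}), which gives Theorem \ref{thm:few}(i). We then perform each update without spare wires (Lemmas \ref{lm:shuffle} \& \ref{lm:parity}), which gives Theorem \ref{thm:zero}. For Theorem \ref{thm:few}(ii), we construct fast updates and divisions (Lemmas \ref{lm:shear} \& \ref{lm:div}), and use a bounded number of them to reduce one multiplication to two of half the length (Lemma \ref{lm:strip}). We need the following standard circuits.

\begin{lemma}[\cite{Barenco,HRS,Gidney}]\label{lm:known}
With one borrowed wire, a NOT with $w$ controls has size $O(w)$, and addition of a constant to a register of $w$ wires has size $O(w\log w)$. With $O(1)$ ancillas, addition of any register to a disjoint register of $w$ wires has size $O(w)$.
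\end{lemma}

Call a permutation of the states of $n$ wires \emph{simple} if it is computed by $O(n\log n)$ gates together with $O(1)$ full gates, where the implied constants are absolute. By Lemma \ref{lm:known}, the full gates are unnecessary if another wire can be borrowed. The next lemma adapts the commutator controls and pivot-flips of \cite{Gidney} to the case in which no wire is idle.

\begin{lemma}\label{lm:simple}
The following permutations are simple:
\begin{enumerate}[(a)]
\item adding a constant to a register, possibly controlled by another wire;
\item flipping a wire if a disjoint register lies in a given interval;
\item for a partition of the wires into registers $u,v$ and intervals $I$ and $J=[\alpha,\beta)$, the map that sends $(u,v)\in I\times J$ to $(u,\alpha+\beta-1-v)$ and fixes all other states.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Lemma \ref{lm:known} handles uncontrolled addition to fewer than $n$ wires. On all $n$ wires, an even constant is added to the top $n-1$ wires, and an increment is a full gate followed by an increment of the bottom $n-1$. Now let $t$ be a control wire. The commutator of $v\mapsto v+c$ with the bitwise complement of $v$, the latter controlled by $t$, adds $2ct$ to $v$. To add $t$ to $v$, increment the register $2v+t$ and flip $t$.

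(b) To flip $t$ if $v<K$, subtract $K$ from the register $2^{|v|}t+v$ and add $K$ to $v$. An interval takes two such tests.

(c) Assume $|J|\ge2$, let $m=\fl{|J|/2}$, and split $v$ into its top wire $t$ and the remaining wires $v'$. Add a constant that moves $J$ to $[-m,m)$ or $[-m,m+1)$ modulo $2^{|v|}$. In the second case, decrement $v'$ if $t=0$. Then complement $v'$ if $t=1$. These operations conjugate our map to the one that flips $t$ if $u\in I$ and $v'<m$.

It suffices to treat $I=[0,K)$, and, by (b), we may assume $|u|\ge1$. Write $u=2u'+d$. The commutator of ``flip $d$ if $u'<\fl{K/2}$'' and ``flip $t$ if $d=1$ and $v'<m$'' flips $t$ if $u<2\fl{K/2}$ and $v'<m$. If $K$ is odd, we also flip $t$ if $u=K-1$ and $v'<m$. All three operations are of type (b).
\end{proof}

Taking $u$ empty in (c), we can reverse any interval of $[0,2^n)$. Three reversals exchange two adjacent intervals, and so $x\mapsto\pm x+c\bmod N$, extended by the identity, is simple.

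Lemma \ref{lm:simple} also gives long division in place. Suppose that $d\le2^w$ and that $w+1$ wires hold $x<2d$. Subtract $d$, add $d$ to the bottom $w$ wires if the top wire is one, and flip the top wire. The result is $(\fl{x/d},x\bmod d)$. Applying this \emph{division step} $k$ times, from the top down, does the same for any $x<2^kd$ held on $k+w$ wires.

Now run Euclid's algorithm, whose steps are alternately upper and lower unitriangular. Set $r_{-1}=N$, $r_0=a$, $q_{-1}=0$, $q_0=1$, and
$$k_i=\fl{r_{i-1}/r_i},\qquad r_{i+1}=r_{i-1}-k_ir_i,\qquad q_{i+1}=q_{i-1}+k_iq_i$$
for $0\le i<T$, where $r_T=0$ and $r_{T-1}=1$. By induction,
\begin{equation}\label{eq:euclid}
q_ir_{i-1}+q_{i-1}r_i=N\qquad\text{and}\qquad aq_i\equiv(-1)^ir_i \pmod N.
\end{equation}
In particular $q_T=N$. As $T=O(n)$ and $\prod_i k_i\le N$, we have $\sum_i(1+\log k_i)=O(n)$. Define
$$S_i=\big([0,r_i)\times[q_i-q_{i-1},q_i)\big)\ \cup\ \big([r_i,r_i+r_{i-1})\times[0,q_i)\big).$$
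These sets of $N$ points are the classical two-tower models of a rotation, and the following map is the associated cutting and stacking; see, e.g., \cite{Rauzy}.

\begin{lemma}\label{lm:euclid}
For $(z,h)\in S_i$ with $i<T$, write $z=mr_i+z'$ with $0\le z'<r_i$, let $h'=(m-1)q_i+q_{i-1}+h$, and set
$$F_i(z,h)=\begin{cases}(z'+r_{i+1},\ q_{i+1}-1-h')&\text{if }h'<q_{i+1},\\ (z',\ 2q_{i+1}-1-h')&\text{otherwise.}\end{cases}$$
Then $F_i$ is a bijection from $S_i$ to $S_{i+1}$. Moreover, there is a constant $c$ such that, for all $y\in[0,N)$,
$$F_{T-1}\cdots F_0(a+y,0)=\big(0,\ ((-1)^Ta^{-1}y+c)\bmod N\big).$$
\end{lemma}

\begin{proof}
Call the points of $S_i$ with a given $z$ a column, and those with a given $m$ a cell. Cell $0$ has $r_i$ columns of height $q_{i-1}$, each of the cells $1,\dots,k_i$ has $r_i$ columns of height $q_i$, and cell $k_i+1$ has $r_{i+1}$ columns of height $q_i$. The map $(z,h)\mapsto(z',h')$ stacks cells $0,\dots,k_i$ to form $[0,r_i)\times[0,q_{i+1})$, and sends the last cell to $[0,r_{i+1})\times[q_{i+1},q_{i+1}+q_i)$. The two cases of $F_i$ carry these rectangles onto those of $S_{i+1}$.

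Let $\varphi_i(z,h)=z+(-1)^iah$. By \eqref{eq:euclid}, modulo $N$ and in both cases,
\begin{align*}
\varphi_i(z,h)&\equiv \varphi_i(z',h')+(-1)^ia(q_i-q_{i-1}),\\
\varphi_{i+1}(F_i(z,h))&\equiv \varphi_i(z',h')+2r_{i+1}+(-1)^ia.
\end{align*}
Thus $\varphi_{i+1}\circ F_i-\varphi_i$ is constant modulo $N$. The claim follows, as $S_0=[a,a+N)\times\{0\}$ and $S_T=\{0\}\times[0,N)$.
\end{proof}

We can now prove Theorem \ref{thm:few}(i). At stage $i$, let $k=\ce{\log(k_i+2)}$, and store $z$ on $k+\ce{\log r_i}$ wires and $h$ on $\ce{\log q_i}$ wires. Since $(k_i+2)r_iq_i\le3N$, this takes at most $n+4$ wires. Division of $z$ by $r_i$ produces $m$ and $z'$. Division by $q_i$, run backwards, merges $m$ and $h$ into $mq_i+h$, and adding a constant gives $h'$.

Record in one more wire whether $h'<q_{i+1}$, and extend $z'$ by another. If the inequality holds, add $r_{i+1}$ to $z'$; if not, subtract $q_{i+1}$ from $h'$. The record is erased by comparing the first coordinate with $r_{i+1}$. Reversing $[0,q_{i+1})$ in the second coordinate completes $F_i$. A seventh ancilla serves as the borrowed wire, and leading zeros are reassigned between stages by relabeling wires.

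Stage $i$ has size $O((1+\log k_i)\,n\log n)$, so the total is $O(n^2\log n)$. After $O(n)$ swaps to undo the relabeling, and one map $x\mapsto\pm(x-c)\bmod N$, we have multiplied by $a^{-1}$. The reversed circuit multiplies by $a$.

To remove the ancillas, we store a point of $S_i$ by its rank. We view a permutation of $[0,2^n)$ as a rearrangement of a list. An \emph{unshuffle} rearranges consecutive blocks
$$A_1B_1A_2B_2\cdots A_RB_R\qquad\text{into}\qquad A_1\cdots A_RB_1\cdots B_R,$$
where the $A_j$ have a common length, as do the $B_j$. A \emph{block reversal} reverses each of $R$ consecutive blocks of equal length. Both fix the rest of the list.

\begin{lemma}\label{lm:shuffle}
Every unshuffle and every block reversal is a product of $O(n)$ simple permutations.
\end{lemma}

\begin{proof}
Let $d$ be the length of a pair $A_jB_j$, or of a block to be reversed, and let $k=\ce{\log R}$ and $w=\ce{\log d}$. As $Rd\le2^n$, we have $k+w\le n+1$. If equality holds, then $k\ge1$, and we treat the first $2^{k-1}$ pairs or blocks and the remaining ones separately, following this, for an unshuffle, by one exchange of adjacent intervals. We may therefore assume $k+w\le n$. Conjugating by an addition, we may also assume that the blocks begin at zero.

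For $0\le j\le k$, let $G_j$ consist of the first $k-j$ steps of division by $d$ on the bottom $k+w$ wires. It is a permutation of all $2^n$ states, and it sends $x<Rd$ to
$$u=\fl{x/(2^jd)},\qquad v=x\bmod 2^jd,$$
where $v$ occupies the bottom $w+j$ wires and $u$ the rest. Let $\sigma$ be as in Lemma \ref{lm:simple}(c), with $I\times J\subset G_j([0,Rd))$. Then $G_j^{-1}\sigma G_j$ reverses the interval $2^jdu+J$ for each $u\in I$ and fixes every other state, regardless of how $G_j$ acts outside $[0,Rd)$. With $j=0$, this gives the block reversal.

For the unshuffle, we use the usual merging procedure, in rounds $j=1,\dots,k$. In round $j$, the pairs are divided into groups of $2^j$, the last of which may be incomplete. Each group has the form $A'B'A''B''$, where $A'B'$ and $A''B''$ were unshuffled earlier, and we exchange $B'$ and $A''$. This takes the same three reversals in every complete group, and at most three in the incomplete one. Hence round $j$ equals $G_j^{-1}\sigma_jG_j$, with $\sigma_j$ a product of at most six simple permutations. The product of all rounds is
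$$G_k^{-1}\sigma_k\,(G_kG_{k-1}^{-1})\,\sigma_{k-1}\cdots(G_2G_1^{-1})\,\sigma_1\,G_1,$$
and each $G_jG_{j-1}^{-1}$ is the inverse of a single division step.
\end{proof}

Unshuffles can transpose arrays. An $R\times k$ array of blocks of equal length, listed by rows, is listed by columns after $O(1+\log k)$ unshuffles. Indeed, if $k>1$ is odd, one unshuffle moves the last column to the end. If $k$ is even, one unshuffle separates alternate blocks. This leaves a $2R\times(k/2)$ array listed by rows, whose listing by columns is the one we want.

Let $\rho_i:S_i\to[0,N)$ be the lexicographic rank, so that $S_i$ is listed cell by cell and column by column. By the proof of Lemma \ref{lm:euclid}, $\rho_{i+1}F_i\rho_i^{-1}$ is the following rearrangement.
\begin{enumerate}[(1)]
\item Interleave the columns of cells $1,\dots,k_i$. This is the inverse of the transposition of an $r_i\times k_i$ array.
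\item Interleave the $r_i$ columns of cell $0$ with the resulting $r_i$ blocks of length $k_iq_i$. This is the inverse of an unshuffle.
\item Move the last cell to the front, by an exchange of adjacent intervals.
\item Reverse every new column, by two block reversals.
\end{enumerate}
Each operation fixes $[N,2^n)$. Since $\rho_0(a+y,0)=y$ and $\rho_T(0,h)=h$, Lemmas \ref{lm:euclid} and \ref{lm:shuffle} show that $\mu_{a,N}^{-1}$, and hence $\mu_{a,N}$, is a product of $O(n^2)$ simple permutations. It remains to remove the $O(n^2)$ full gates, for which we follow \cite{SPMH}.

\begin{lemma}\label{lm:parity}
Every circuit on $n\ge4$ wires computes an even permutation. If an even permutation is computed by $s$ gates and $f$ full gates, then it has a circuit of size $s+O(nf)$ on the same $n$ wires.
\end{lemma}

\begin{proof}
Each gate ignores a wire, and so is even. A full gate is a transposition. Moving the full gates to the end by conjugation leaves a circuit of size $s$ followed by $f$ explicit transpositions, and $f$ must be even. A product $\tau_1\tau_2$ of two transpositions equals $(\tau_1\tau)(\tau\tau_2)$ for a transposition $\tau$ disjoint from both, so it suffices to treat two disjoint transpositions.

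Their four points lie in a three-dimensional affine subspace of $\mathbb F_2^n$. With $O(n)$ NOT and CNOT gates, we move it to the subcube on which the last $n-3$ wires are one. Gates on three wires generate all permutations of their eight states. Thus $O(1)$ further gates conjugate the pair of transpositions to a NOT with $n-2$ controls, which has size $O(n)$ by Lemma \ref{lm:known}.
\end{proof}

Theorem \ref{thm:zero} follows by applying Lemma \ref{lm:parity} to $\mu_{a,N}$ if it is even, and to its product with a full gate if it is odd.

We turn to Theorem \ref{thm:few}(ii), beginning with a fast unitriangular update. Its proof uses commutators of updates on borrowed memory, in the manner of \cite{BOC,BCKLS}. Shifting borrowed words to keep them in range is also a device from catalytic computation; compare \cite{CP}.

\begin{lemma}\label{lm:shear}
Let $|u|\le|v|=w$, and let $\theta$ be a rational number with denominator at most $2^w$. Then $(u,v)\mapsto(u,v+\fl{\theta u})$ has a circuit of size $\Ot(w)$ with $O(\log w)$ ancillas.
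\end{lemma}

\begin{proof}
We may assume that $w$ is large. Let $\ell=\fl{w/\log^4w}$ and $b=\ce{\log w}+1$, and choose a multiple $e=s_0\ell$ of $\ell$ with $2w\le e\le3w$. Rounding $\theta$ up to a fraction $c/2^e$ increases $\theta u$ by less than $2^{-w}$, and so preserves $\fl{\theta u}$. We may then reduce $c$ modulo $2^{e+w}$. In terms of the bits of $u$ and $c$, put
$$\gamma_j=\sum_iu_ic_{j-i}\le w,\qquad Y_s=\sum_{j=0}^{\ell-1}\gamma_{s\ell+j}2^j\le w(2^\ell-1).$$
Then $cu=\sum_sY_s2^{s\ell}$, a sum of $O(\log^4w)$ terms. The subroutines below borrow $O(\ell\log^3w)=o(w)$ wires, which we take from a part of $v$ that they do not otherwise touch.

\emph{Step 1: adding $Y_s$ to a register $D$ of at most $2\ell$ wires.} Cut $u$ into pieces of $\ell$ bits. The contribution of one piece to $\gamma_{s\ell},\dots,\gamma_{s\ell+\ell-1}$ consists of coefficients of its product with a fixed polynomial of degree less than $2\ell$. Over any ring, polynomials of degree $O(\ell)$ can be multiplied by a bilinear algorithm with $O(\ell\log\ell\log\log\ell)$ operations \cite{CK}. The contribution is therefore computed by a linear straight-line program of length $O(\ell\log^2\ell)$ over $\Z/2^{2b}\Z$.

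Give each instruction a borrowed word of $2b$ wires, and have it add its result to that word. The program then acts on the vector $t$ of words by $t\mapsto Lt+Bu$, where $L$ is unitriangular and $Bu$ lists the true values of the instructions. With the inputs omitted, it acts by $t\mapsto Lt$. Undoing the latter and then running the former gives $t\mapsto t+Bu$. Do this for every piece, always with the same output words $t_0,\dots,t_{\ell-1}$. We obtain a circuit $E$ of size $\Ot(w)$ that changes only the borrowed words, and adds $\gamma_{s\ell+j}$ to $t_j$ for every $j$.

We must prevent these additions from overflowing. Since $\ell<2^b$, some $b$-bit string is not the top half of any output word. We compute such a string into ancillas one bit at a time, by counting the output words that begin with each extension of the current prefix, choosing a less frequent extension, and erasing the counts. Add the complement of this string, bitwise modulo two, to the top half of every output word. No top half now consists entirely of ones, and so $t_j+\gamma_{s\ell+j}<2^{2b}$.

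Let $P$ add $\sum_j2^jt_j$ to $D$. The words with $j$ in a given class modulo $2b$ concatenate to form a register, so $P$ consists of $2b$ additions. Applying $P^{-1},E,P,E^{-1}$ in this order adds $Y_s$ to $D$ and restores all words. Finally, we undo the change to the top halves and erase the string.

\emph{Step 2: computing $\fl{(Y_s+\kappa)/2^\ell}$, given $0\le\kappa\le w$ in ancillas.} Let $D$ consist of $\ell$ further borrowed wires, holding some $X$, below $b$ ancillas. After we add $Y_s+\kappa$ to $D$, its bottom part holds some $X'$. Its top part holds the desired number, plus one if $X'<X$. It thus suffices to compare $X$ and $X'$. They are never present together, but we can pass back and forth between them with $\Ot(w)$ gates.

For an index $i$ held in ancillas, the number of bit positions $j\ge i$ at which they differ is $\sum_{j\ge i}(X_j+X'_j-2X_jX'_j)$. We accumulate this in a $b$-bit counter. The linear terms are added directly. For the products, borrow $b$-bit words $d_j$. The commutator of ``add $\sum_{j\ge i}d_jX'_j$ to the counter'' and ``add $X_j$ to $d_j$ for all $j$'' adds $\sum_{j\ge i}X_jX'_j$ to the counter and changes nothing else.

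The count for $i=0$ tells us whether $X=X'$. If not, a binary search, with the counter erased after each test, finds the highest position at which they differ, and the bit of $X$ there decides the comparison. We copy out the answer and reverse the computation. This step has size $\Ot(w)$ and uses $O(\log w)$ ancillas.

\emph{Step 3: carries.} Let $\kappa_0=0$ and $\kappa_{s+1}=\fl{(Y_s+\kappa_s)/2^\ell}$. Then $\kappa_s\le w<2^\ell$, and
$$\fl{cu/2^e}=\kappa_{s_0}+\sum_{s\ge s_0}Y_s2^{(s-s_0)\ell}.$$
The number $\varepsilon_s=\kappa_s-\fl{Y_{s-1}/2^\ell}$, where $Y_{-1}=0$, is a single bit. By Step 2, we can compute $\kappa_s$, and then $\varepsilon_{s+1}$, from $\varepsilon_s$, and erase all intermediate values. We reach $\varepsilon_{s_0}$ from $\varepsilon_0=0$ by Bennett's recursion \cite{Bennett}: compute the middle bit, compute the last bit from it, and erase the middle bit. This stores $O(\log s_0)$ bits and takes $s_0^{O(1)}$ steps. We then compute $\kappa_{s_0}$, add it to $v$, and erase it along with $\varepsilon_{s_0}$.

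To add $Y_s2^{(s-s_0)\ell}$, let $D$ be the $2\ell$ wires of $v$ beginning at position $(s-s_0)\ell$, or as many as exist. If $D$ reaches the top of $v$, apply Step 1. Otherwise, add $Y_s<2^{2\ell}$ to $D$ extended by one ancilla, add that ancilla to the part of $v$ above $D$, undo the first addition, and add $Y_s$ to $D$ alone.
\end{proof}

As $\ce{\theta u}=-\fl{-\theta u}$, Lemma \ref{lm:shear} also applies to ceilings.

\begin{lemma}\label{lm:div}
Let $\theta\ge1$ be a rational number with denominator at most $\theta$, let $w=\ce{\log\theta}$ and $k\ge0$, and suppose that $\theta$ is an integer or $\theta\ge2^{k-1}$. Then the map
$$x\mapsto(m,\ x-\ce{m\theta}),\qquad m=\fl{x/\theta},\qquad 0\le x<2^k\theta,$$
is computed in place on $k+w$ wires by a circuit of size $\Ot(k+w)$ with $O(\log(k+w))$ ancillas.
\end{lemma}

\begin{proof}
First suppose $\theta\ge2^{k-1}$. Let $e=\max(0,w-k)$, $d=\ce{\theta/2^e}\le2^k$, and $\theta'=2^ed$. Then $0\le\theta'-\theta<2^e\le2^{1-k}\theta$, so $m'=\fl{x/\theta'}$ satisfies $\delta:=m-m'\in\{0,1,2\}$. We divide by $\theta'$, which amounts to dividing the top $k+w-e$ wires by $d$, and then correct the result.

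Pad both output registers with $O(1)$ ancillas, so that the second has $W=w+O(1)$ wires and is at least as long as the first. This is possible because $k\le w+1$. By Lemma \ref{lm:shear}, we can add $m'\theta'$ to the second register, which then holds $x\bmod2^W$. The numbers $x-\ce{(m'+i)\theta}$, for $i=1,2$, are $O(\theta)$ in absolute value. With enough padding, we can form each of them temporarily in the second register and read its sign. The signs determine $\delta$, which we store in ancillas and add to $m'$. In the same way, we temporarily form $x-m\theta'=O(\theta)$, and erase $\delta=-\fl{(x-m\theta')/\theta'}$ by comparisons with constants. Subtracting $\ce{m\theta}$ completes the division.

Thus, at a cost of $\Ot(k+w)$, every case reduces to that of an integer divisor $d\le2^k$. Let $C(k)$ be the size needed in that case. As in long division, we can find the top and bottom halves of the quotient by two successive divisions by $d$. Applying the above reduction to each, when necessary, gives
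$$C(k)\le C(\ce{k/2})+C(\fl{k/2})+\Ot(k),\qquad C(1)=O(1),$$
and so $C(k)=\Ot(k)$. No ancilla is held during a recursive call.
\end{proof}

Like Zalka \cite[Sec.~5.2]{Zalka}, we now write $a$ as a quotient of short numbers. Let $(q,r)$ be a shortest non-zero vector, in the maximum norm, of the lattice $\{(q,r)\in\Z^2\mid aq\equiv r\bmod N\}$. By Minkowski's theorem, $|q|,|r|\le\sqrt N$, and neither vanishes because $a$ is a unit. Since negation modulo $N$ is simple, we may replace $a$ by $N-a$ if necessary, and assume $q,r>0$. The integer $p=(aq-r)/N$ is coprime to $q$, as a common divisor $g>1$ would give the shorter lattice vector $(q/g,r/g)$. Consider the strip
$$\Sigma=\{(z,h)\in\Z^2\mid 0\le qz+rh<N\}.$$

\begin{lemma}\label{lm:strip}
There is a bijection $y\mapsto(z,h)$ from $[0,N)$ to $\{(z,h)\in\Sigma\mid0\le h<q\}$ with $z+ah\equiv y\pmod N$. The map $y\mapsto(z+r,h)$ is computed in place on $\log N+O(1)$ wires by one multiplication by a unit modulo $q$, together with $\Ot(\log N)$ gates. These gates use $O(\log n)$ ancillas, none of which is held during the multiplication.
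\end{lemma}

\begin{proof}
Define, in turn,
$$\eta=\fl{qy/N},\quad j=y-\ce{N\eta/q},\quad h=p^{-1}\eta\bmod q,\quad z=j-\fl{rh/q}.$$
As $aqh=rh+Nph$ and $ph\equiv\eta\pmod q$, the number $(N\eta+rh)/q$ is an integer congruent to $ah$ modulo $N$. Being an integer, it equals $\ce{N\eta/q}+\fl{rh/q}=y-z$. Hence $z+ah\equiv y$, and $qz+rh=qy-N\eta\in[0,N)$. Conversely, given $(z,h)\in\Sigma$ with $0\le h<q$, set $\eta=ph\bmod q$ and $y=z+(N\eta+rh)/q$. Then $0\le qy-N\eta<N$, so $y\in[0,N)$ and $\eta=\fl{qy/N}$. The map is therefore a bijection.

Lemma \ref{lm:div}, with $\theta=N/q\ge q$ and $k=\ce{\log q}$, converts $y$ to $(\eta,j)$. A multiplication modulo $q$ converts $\eta$ to $h$. Finally, Lemma \ref{lm:shear} and a constant addition convert $j$ to $z+r$, which satisfies $0<z+r<2N/q$.
\end{proof}

The situation is symmetric under the exchange of $(a,q,z)$ with $(a^{-1},r,h)$, and this exchange preserves the inequality defining $\Sigma$. So Lemma \ref{lm:strip} also gives a bijection $x\mapsto(z',h')$ from $[0,N)$ to $\{(z',h')\in\Sigma\mid0\le z'<r\}$, with $h'+a^{-1}z'\equiv x$. Its circuit uses one multiplication modulo $r$, and outputs $(z',h'+q)$.

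It remains to join the two circuits. Starting from $y$, compute $(z+r,h)$ with the first. Divide $z+r$ by $r$, obtaining a quotient $m<2N/(qr)$ and a remainder $z'$. Then run a division by $q$ backwards to merge $m$ and $h$ into $mq+h=:h'+q$. By Lemma \ref{lm:div}, this takes $\Ot(\log N)$ gates, and the data occupy $\log N+O(1)$ wires throughout. We have
$$(z',h')=(z,h)+(m-1)(-r,q),$$
so $(z',h')\in\Sigma$ and $z'+ah'\equiv y\pmod N$. Running the second circuit backwards therefore produces $x=a^{-1}y\bmod N$. Reversing the whole construction gives multiplication by $a$.

We have reduced a multiplication modulo $N$ to multiplications modulo $q,r\le\sqrt N$ and $\Ot(\log N)$ further gates. We recurse until the modulus is one. The depth is $O(\log n)$, and the logarithms of the moduli at each depth sum to at most $n$, so the total size is $\Ot(n)$. Each level holds $O(1)$ extra wires during its recursive calls, and all levels share the ancillas of Lemmas \ref{lm:shear} and \ref{lm:div}. Hence $O(\log n)$ ancillas suffice, and Theorem \ref{thm:few} is proved.

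\end{document}
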